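\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calJ}{\mathcal J}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ii}{\mathrm i}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Limiting Configurations of Higgs Bundles\\ with Arbitrary Spectral Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the harmonic metrics along a ray $(E,t\theta)$ of polystable Higgs
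bundles on a compact Riemann surface. We prove that, after rescaling the
semisimple part of the Higgs field, the solutions of Hitchin's equations
converge away from the discriminant as $t\to\infty$. The rank is arbitrary,
strongly parabolic structures are allowed, and the spectral curve may be
singular, reducible or non-reduced. The limit comes from a complex variation of
Hodge structure on the reduced spectral curve. We compute it by minimizing an
explicit functional on broken geodesics in Bruhat--Tits buildings. For reduced
spectral curves this determines the parabolic weights of the limiting
configuration and extends Mochizuki's rank-two theorem to every rank.
\end{abstract}

\tableofcontents

\section{Introduction}

A Higgs bundle $(E,\theta)$ of degree zero on a compact Riemann surface $X$
admits a harmonic metric exactly when it is polystable \cite{Hit87,Sim92}. The
same holds in the presence of parabolic structures \cite{Sim90}. Scaling
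$\theta$ preserves polystability, so one obtains metrics $h_t$ with
\begin{equation}\label{eq:hitchin}
 F_{h_t}+t^2[\theta,\theta^{\dagger_{h_t}}]=0,\qquad t>0.
\end{equation}
Unless $\theta$ is nilpotent, these solutions leave every compact subset of the
moduli space as $t\to\infty$. Their limit away from the discriminant, when it
exists, is called the limiting configuration. Knowing it is the first step in
the comparisons of the Hitchin and semi-flat metrics in
\cite{Fre20,Moc23,FMSW22,Cao26}.

Mazzeo--Swoboda--Weiss--Witt found the limit in rank two for smooth spectral
curves \cite{MSWW16}. In higher rank, Collier--Li treated certain cyclic Higgs
bundles \cite{CL17}, and Fredrickson treated generic spectral curves
\cite{Fre18}. Mochizuki--Szab\'o proved exponential convergence for Higgs
bundles induced by a line bundle on the normalization of the spectral curve
\cite{MS23}. In the parabolic case the limit was found by
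Fredrickson--Mazzeo--Swoboda--Weiss in rank two \cite{FMSW22}, and by Cao for a
rank-three family on the three-punctured sphere \cite{Cao26}.

Less is known on singular Hitchin fibers. For reduced spectral curves,
Mochizuki proved that the equations decouple in every rank, and he determined
the limit in rank two \cite{Moc16}. His answer involves parabolic weights which
depend on both local and global data. He--Mazzeo--Na--Wentworth used it to
compare two compactifications of the rank-two moduli space \cite{HMNW}. For
arbitrary Higgs bundles there are the compactness results of He \cite{He20} and
the decoupling estimates of Sagman--Smillie \cite{SS25}. These give limits along
subsequences. To our knowledge, neither the uniqueness nor the value of such a
limit was known for general singular spectral curves of rank at least three. At
the other extreme, a nilpotent Higgs field on a closed surface converges to a
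variation of Hodge structure, by properness of the Hitchin map and
\cite{Sim92}.

We consider a polystable strongly parabolic Higgs bundle $(E,\theta)$ of degree
zero and of any rank $r$. Ordinary Higgs bundles are included, and other degrees
reduce to degree zero by a scalar parabolic twist. Let $D$ be a nonempty finite
set containing the parabolic points and the points where the number of distinct
eigenvalues of $\theta$ drops. On $X^\circ=X\setminus D$ there is a holomorphic
Jordan decomposition $\theta=\theta_s+\theta_n$. The reduced spectral curve
restricts to an unramified cover $\Sigma^\circ\to X^\circ$, with tautological
one-form $\eta$.

Our first result is that the limit always exists.

\begin{thm}\label{thm:main}
As $t\to\infty$, the family $(E,\theta_s+t\theta_n,h_t)$ converges in
$C^\infty_{\rm loc}(X^\circ)$, modulo unitary gauge transformations, to a tame
harmonic bundle $(E_\infty,\theta_\infty,h_\infty)$. This limit is the direct
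image of $(\mathcal V,\eta+N)$, where $(\mathcal V,N)$ is the harmonic bundle of
a polarized complex variation of Hodge structure on $\Sigma^\circ$.
\end{thm}

Our second result computes the limit. After passing to a finite cover and to
stable summands, we may assume that $(E,\theta)$ is stable and that its distinct
eigenvalues are global one-forms $\phi_\alpha$. Fix an integer $m\geq1$ larger
than the vanishing orders of their differences. At $p\in D$, the bundle $E$ is a
point $y_{p,0}$ of the Bruhat--Tits building of $\mathrm{GL}_r$. We consider
chains $y_{p,0},\dots,y_{p,m}$ in which $y_{p,j}$ separates all eigenvalues
whose difference vanishes to order less than $j$. We also consider real
filtrations $c$ of $E$ which are compatible with $\theta_s$ and are raised by at
least one by $\theta_n$. Put
\begin{equation}\label{eq:J}
 \calJ(c,y)=\frac12\sum_{p\in D}\sum_{j=1}^m d(y_{p,j-1},y_{p,j})^2
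 +\frac{m|D|}2\,|c|^2-\deg_y(c).
\end{equation}
The terms are defined in Subsection~\ref{subsec:functional}. There we also
attach to $(c,y)$ a parabolic Higgs bundle $(\bar E,\bar\theta)$. It is the
associated graded of $c$, with parabolic structure $y_{p,m}-mc$ at $p$.

\begin{thm}\label{thm:identify}
In this situation $\calJ$ attains its minimum. For every minimizer,
$(\bar E,\bar\theta)$ is semistable of degree zero, and
$(E_\infty,\theta_\infty,h_\infty)$ is the harmonic bundle attached to the sum
of its Jordan--H\"older factors.
\end{thm}

Near $p$, different eigenvalues decouple at different scales $|z|=t^{-1/j}$. The
point $y_{p,j}$ describes the metric at the $j$-th scale. From a minimizer we
build a model metric which is nearly flat between these scales and has a corner
at each of them. It is not an approximate solution of \eqref{eq:hitchin}, and we
never solve a local model equation. Minimality lets us make the block diagonal
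part of each corner small. The rest of the corner is invisible to the function
$\beta^{-1}\log\tr s^\beta$ of the relative endomorphism $s$, provided that
$\beta$ tends to zero at a suitable rate. The maximum principle then produces
morphisms from the exterior powers of $\bar E$ to those of any subsequential
limit, and these morphisms identify the limit.

Finally, we specialize to reduced spectral curves.

\begin{thm}\label{thm:reduced}
Suppose that $\theta$ has distinct eigenvalues at a general point, and let $L$
be the eigenline bundle on $\Sigma^\circ$.
\begin{enumerate}
\item[(a)] After multiplication by a positive constant on each component of
$\Sigma^\circ$, the metric $h_t|_L$ converges in $C^\infty_{\rm loc}$ to a flat
metric. On a cover as above, its weights at $p$ are $y_{p,m}-mc$.
\item[(b)] If the spectral curve is irreducible, the weights at $p$ depend only
on the germ of $(E,\theta)$ at $p$. They are given by the end point of the
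unique chain minimizing $\sum_jd(y_{p,j-1},y_{p,j})^2$.
\item[(c)] Suppose in addition that $p$ is not parabolic and that $\theta/dz$
has a cyclic vector $\sigma$ at $p$. Let $P(z,\lambda)$ be the characteristic
polynomial of $\theta/dz$. Then the component of $\sigma$ in $L$ has limiting
norm comparable to $|\partial_\lambda P|^{-1/2}$.
\end{enumerate}
\end{thm}

Example~\ref{ex:two} recovers Mochizuki's rank-two weights.
Example~\ref{ex:three} shows that in rank three the weights depend on the
contact orders of the branches, even for irreducible spectral curves. We obtain
no rate of convergence, and we make no claim about the Hitchin metric near
singular fibers.

Several ingredients come from earlier work. The balance between local weights
and global rescalings was found in rank two in \cite{Moc16}. The local estimates
of Subsection~\ref{subsec:apriori} are those of \cite{Sim90,Moc16,SS25}. Small
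powers of $s$ appear in \cite{UY86}, and Lemma~\ref{lem:KN} is a standard
argument with Busemann functions \cite{KLM09}. The description of degenerating
Hermitian metrics by non-Archimedean objects is a theme of \cite{KNPS15,HKKP23}.
The symmetric pairing behind Theorem~\ref{thm:reduced}(c) is a local version of
a device used in \cite{MS23}.

Section~\ref{sec:prelim} recalls norms and filtered Higgs bundles and proves
compactness. Section~\ref{sec:geodesics} solves the variational problem.
Section~\ref{sec:comparison} constructs the model metrics and compares them with
$h_t$. Theorems~\ref{thm:main} and~\ref{thm:identify} are proved in
Section~\ref{sec:convergence}, and Theorem~\ref{thm:reduced} in
Section~\ref{sec:reduced}.

\section{Preliminaries}\label{sec:prelim}

We describe parabolic structures by norms, which puts the given bundle, the
intermediate scales and the limit on the same footing.

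\subsection{Norms and filtrations}

Let $V$ be a vector space of dimension $r$ over the field $\C(X)$ of meromorphic
functions. Given $p\in X$, we write $z\in\C(X)$ for a function with a simple
zero at $p$.

\begin{defn}
A \emph{norm} $y$ at $p$ and a \emph{filtration} $c$ are functions
$V\to\R\cup\{\infty\}$ of the form
$$
 y\Bigl(\sum f_ie_i\Bigr)=\min_i\bigl(\ord_pf_i+y(e_i)\bigr),\qquad
 c\Bigl(\sum f_ie_i\Bigr)=\min_{f_i\ne0}c(e_i)
$$
for some basis $(e_i)$, which is then called \emph{adapted}. A norm or
filtration is \emph{split} by a direct sum decomposition if it has an adapted
basis contained in the union of the summands.
\end{defn}

We use the following standard facts \cite{GI63,Par00,BE21}. Norms and
filtrations pass to subspaces, quotients and tensor constructions. For instance,
if $\xi e_l=\sum_i\xi_{il}e_i$, then
\begin{equation}\label{eq:opnorm}
 y(\xi)=\min_{i,l}\bigl(\ord_p\xi_{il}+y(e_i)-y(e_l)\bigr).
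\end{equation}
Two norms, or a norm and a filtration, have a common adapted basis. It can be
chosen compatible with any decomposition which splits both. In such a basis put
$$
 d(y,y')^2=\sum_i\bigl(y(e_i)-y'(e_i)\bigr)^2,\qquad |c|^2=\sum_ic(e_i)^2.
$$
The norms at $p$ form a CAT(0) space, the extended Bruhat--Tits building. Its
geodesics are affine in common adapted bases.

Let $\gr^\mu_cV=\{c\geq\mu\}/\{c>\mu\}$. Fix generators of the lines
$\det\gr_c^\mu V$, and let $\langle c,y\rangle$ be the sum of their norms
weighted by $\mu$. In a basis adapted to $c$ and $y$, this is
$\sum_ic(e_i)y(e_i)$ plus a constant depending on the basis. It is a multiple of
a Busemann function, and
\begin{equation}\label{eq:busemann}
 |\langle c,y\rangle-\langle c,y'\rangle|\leq|c|\,d(y,y').
\end{equation}

The \emph{reduction} of $y$ is the graded complex vector space
$$
 W=\bigoplus_{0\leq\lambda<1}W_\lambda,\qquad
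 W_\lambda=\{y\geq\lambda\}/\{y>\lambda\}.
$$
An adapted basis is \emph{normalized} if $0\leq y(e_i)<1$. The normalized bases
are the lifts of the homogeneous bases of $W$. All subspaces and filtrations of
$W$ are understood to be graded. For two filtrations $v,w$ of $W$, put
$\langle v,w\rangle=\sum v(e_i)w(e_i)$ in a common adapted basis. Let $\deg_vU$
be the sum of the weights induced by $v$ on a subspace $U$. If $\mu_0$ lies
below all weights of $w$, then
\begin{equation}\label{eq:pairing}
 \langle v,w\rangle=\mu_0\deg_vW+\int_{\mu_0}^\infty\deg_v\{w\geq\mu\}\,d\mu.
\end{equation}

\begin{lem}\label{lem:germs}
Let $w$ be a filtration of $W$.
\begin{enumerate}
\item[(a)] For a normalized basis whose reduction is adapted to $w$, put
$y^\varepsilon(e_i)=y(e_i)+\varepsilon w(e_i)$. The germ of $y^\varepsilon$ for
small $\varepsilon\geq0$ is independent of the basis. We call $w$ its velocity.
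\item[(b)] Given a norm $y'$, or a filtration $c$, there is such a basis which
is also adapted to $y'$, respectively to $c$.
\end{enumerate}
\end{lem}

\begin{proof}
For two bases as in (a), write $e'_l=\sum g_{il}e_i$. Then
$\ord_pg_{il}+y(e_i)-y(e'_l)\geq0$, and equality forces $w(e_i)\geq w(e_l')$.
The inequality therefore persists for small $\varepsilon$, and the same holds
for $g^{-1}$.

For (b), start with a normalized basis adapted to $y'$ or $c$. Let $v$ be the
filtration of $W$ with weights $y'(e_i)-y(e_i)$, respectively $c(e_i)$. A
homogeneous basis of $W$ adapted to $v$ and $w$ differs from the given one by a
constant matrix which respects the grading and $v$. The same matrix gives the
required basis of $V$.
\end{proof}

\subsection{Filtered Higgs bundles and harmonic metrics}

\begin{defn}
A \emph{filtered bundle} $E$ on $(X,D)$ is a holomorphic vector bundle on $X$,
with space of meromorphic sections $V$, together with a norm $y_p$ for each
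$p\in D$. For $p\notin D$, let $y_p$ be the order of vanishing in $E$. The
degree is
$$
 \deg E=\sum_{p\in X}y_p(e_1\wedge\dots\wedge e_r),
$$
for any basis of $V$. Let $\theta$ be a meromorphic Higgs field which is
holomorphic on $X^\circ$, and write $\theta=\Theta\,dz/z$ near $p\in D$. It is
\emph{regular} if $y_p(\Theta)\geq0$, and \emph{strongly parabolic} if
$y_p(\Theta)>0$, for all $p\in D$.
\end{defn}

Filtered bundles are identified if they have the same $V$ and the same norms.
The parabolic points are those where $y_p$ is not integer-valued. Stability is
tested on $\theta$-invariant subspaces of $V$ with their induced norms. A metric
on $X^\circ$ is \emph{adapted} if, near each $p\in D$, it lies within a factor
$|\log|z||^C$ of the diagonal metric with $|e_i|=|z|^{y_p(e_i)}$. A harmonic
bundle is \emph{tame} if the eigenvalues of its Higgs field have at most simple
poles. We use these results of Simpson \cite{Sim90}.

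\begin{enumerate}
\item[(S1)] Orders of growth turn a tame harmonic bundle on $X^\circ$ into a
polystable regular filtered Higgs bundle of degree zero, to which the metric is
adapted. This is compatible with tensor operations and pullback, and it is a
bijection on isomorphism classes.
\item[(S2)] If $\Pi$ is the orthogonal projection onto an invariant subbundle
$E'$, then $\|\bar\partial\Pi\|_{L^2}^2+\|[\theta,\Pi]\|_{L^2}^2$ is a universal
positive multiple of $-\deg E'$.
\item[(S3)] If the eigenvalues of $\theta$ have zero residues, the monodromy is
semisimple and determines the harmonic bundle.
\item[(S4)] A tame harmonic bundle which is isomorphic to all of its rotations
$\theta\mapsto e^{\ii\phi}\theta$ underlies a polarized complex variation of
Hodge structure.
\end{enumerate}

\begin{lem}\label{lem:tannaka}
The semistable regular filtered Higgs bundles of degree zero on $(X,D)$ form a
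neutral Tannakian category. The fiber at any $o\in X^\circ$ is a fiber functor,
and the simple objects are the stable ones.
\end{lem}

\begin{proof}
The coimage of a morphism has degree at least zero, and the saturated image has
degree at most zero. The map between them is generically invertible and does not
decrease any $y_p$. It therefore preserves every $y_p$. Hence the category is
abelian and the fiber at $o$ is exact and faithful. By (S1), a tensor product of
stable objects is polystable. Jordan--H\"older filtrations then show that tensor
products of semistable objects are semistable. Duals are clear, and
\cite[Theorem~2.11]{DM82} applies.
\end{proof}

\subsection{A priori estimates}\label{subsec:apriori}

The monodromy of $\Sigma^\circ\to X^\circ$ defines a Galois cover
$\varpi:\widetilde X\to X$, unramified over $X^\circ$, on which the eigenvalues
of $\theta$ are single-valued. We call it the \emph{splitting cover}. The
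pullback of $(E,\theta)$ is polystable and strongly parabolic. Until
Subsection~\ref{subsec:descent} we assume that
\begin{equation}\label{eq:split}
 \det(\eta-\theta)=\prod_\alpha(\eta-\phi_\alpha)^{r_\alpha}
\end{equation}
with distinct one-forms $\phi_\alpha$ on $X$. They are holomorphic because
$\theta$ is strongly parabolic. Let $V=\bigoplus V_\alpha$ be the decomposition
into generalized eigenspaces. Its projections $\pi_\alpha$ are holomorphic on
$X^\circ$, and $\theta_s=\sum\phi_\alpha\pi_\alpha$.

Fix a complete $\theta$-invariant flag in $V$. Its $h_t$-orthogonal splitting
gives $\theta=\theta_d+\theta_u$, with $\theta_d$ diagonal and $\theta_u$
strictly upper triangular. Constants $C$ are independent of $t\geq1$.

\begin{prop}\label{prop:apriori}
\leavevmode
\begin{enumerate}
\item[(a)] We have $t^2\|\theta_u\|^2_{L^2,h_t}\leq C$.
\item[(b)] If a local holomorphic endomorphism $\xi$ commutes with $\theta$,
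then $\log|\xi|_{h_t}$ is subharmonic.
\item[(c)] Every sequence $t\to\infty$ has a subsequence along which
$(E,\theta_s+t\theta_n,h_t)$ converges in $C^\infty_{\rm loc}(X^\circ)$, modulo
unitary gauge, to a tame harmonic bundle. The $\pi_\alpha$ converge to
orthogonal projections.
\end{enumerate}
\end{prop}

\begin{proof}
For (a), apply (S2) to $t\theta$ and sum over the members of the flag. Write
$\theta=\varphi\,dz$ locally. Equation~\eqref{eq:hitchin} gives
\begin{equation}\label{eq:bochner}
 \partial_z\partial_{\bar z}|\xi|^2=|\nabla_z\xi|^2+t^2|[\varphi^\dagger,\xi]|^2,
\end{equation}
and (b) follows from the Cauchy--Schwarz inequality.

For (c) we work on a disk in $X^\circ$, which we shrink as needed. By (a), (b)
and the mean value inequality, $|\varphi|\leq C$. The $\pi_\alpha$ and the
nilpotent part $\varphi_n$ are polynomials in $\varphi$ with bounded
coefficients, so they are bounded too. The polynomial giving $\varphi_n$
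vanishes on $\varphi_d$. Hence $|\varphi_n|\leq C|\varphi_u|$, and (a), (b) give
$t|\varphi_n|\leq C$.

With respect to the image of $\pi_\alpha$ and its orthogonal complement, write
$$
 \pi_\alpha=\begin{pmatrix}1&\rho\\0&0\end{pmatrix},\qquad
 \varphi=\begin{pmatrix}\varphi_1&*\\0&\varphi_2\end{pmatrix}.
$$
The lower left block of $[\varphi,\pi_\alpha^\dagger]$ is
$\varphi_2\rho^\dagger-\rho^\dagger\varphi_1$. Its norm is at least
$C^{-1}|\rho|$, because $\varphi_1$ and $\varphi_2$ are bounded and have
separated spectra. Since $|\pi_\alpha|^2=r_\alpha+|\rho|^2$,
equation~\eqref{eq:bochner} gives $\Delta|\rho|^2\geq C^{-1}t^2|\rho|^2$. By the
maximum principle, $\pi_\alpha-\pi_\alpha^\dagger$ is exponentially small in
$t$.

Now $[\varphi,\varphi^\dagger]-[\varphi_n,\varphi_n^\dagger]$ is a combination
of commutators with the $\pi_\alpha-\pi_\alpha^\dagger$. The curvature is
therefore $-[t\theta_n,t\theta_n^\dagger]$ up to an exponentially small term,
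and in particular it is bounded. Choose local Coulomb gauges \cite{Uhl82}. If
the connection is bounded in $W^{k,q}$, with $q>2$, then the holomorphic
sections $\pi_\alpha$ and $t\varphi_n$ are bounded in $W^{k+1,q}$. By
interpolation, the error term is exponentially small in $W^{k,q}$. So the
curvature is bounded in $W^{k,q}$ and the connection in $W^{k+1,q}$. Induction
on $k$ gives smooth subsequential convergence. In the limit the $\pi_\alpha$ are
orthogonal and commute with the nilpotent part, so Hitchin's equations hold. The
eigenvalues of the limit are the $\phi_\alpha$, so it is tame.
\end{proof}

\section{Broken geodesics}\label{sec:geodesics}

We now solve the algebraic problem and derive the two properties of its
solutions which are needed for the analysis.

\subsection{The functional}\label{subsec:functional}

Fix $m\geq1$ with $m>\ord_p(\phi_\alpha-\phi_{\alpha'})$ for all $p\in D$ and
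$\alpha\ne\alpha'$. For $0\leq j\leq m$, the \emph{clusters of level $j$} at $p$
are the equivalence classes of the relation
$\ord_p(\phi_\alpha-\phi_{\alpha'})\geq j$. There is one cluster of level $0$,
and the clusters of level $m$ are singletons. For a cluster $S$ put
$\pi_S=\sum_{\alpha\in S}\pi_\alpha$. A norm, basis or subspace is called
\emph{$j$-split} if it is compatible with the decomposition given by the
$\pi_S$ of level $j$.

\begin{defn}
An \emph{admissible pair} $(c,y)$ consists of
\begin{enumerate}
\item[(i)] a filtration $c$ of $V$, split by $\bigoplus V_\alpha$, such that
$c(\theta_n\sigma)\geq c(\sigma)+1$ for all $\sigma\in V$;
\item[(ii)] a $j$-split norm $y_{p,j}$ at $p$, for each $p\in D$ and
$1\leq j\leq m$.
\end{enumerate}
We write $y_{p,0}$ for the norm of $E$ at $p$.
\end{defn}

In (i) the one-form factor is trivialized by any nonzero meromorphic form.
Admissible pairs exist, since $\theta_n$ is nilpotent. Let $E^y$ be obtained
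from $E$ by replacing each $y_{p,0}$ with $y_{p,m}$, and put
$$
 \deg_y(c)=\sum_\mu\mu\deg\gr^\mu_cE^y.
$$
This completes the definition \eqref{eq:J} of $\calJ$.

The bundle $\bar E$ is $\bigoplus_\mu\gr_c^\mu E^y$, with the norm of the
$\mu$-th summand shifted by $-m\mu$ at each $p\in D$. Its Higgs field is
$\bar\theta=\theta_s+\bar\theta_n$, where $\bar\theta_n$ is the map from
$\gr^\mu_c$ to $\gr_c^{\mu+1}$ induced by $\theta_n$.

Join the points $y_{p,j}$ by geodesics to form a path $y_p(\nu)$, $\nu\geq0$,
with $y_p(j)=y_{p,j}$. Continue it for $\nu\geq m$ in the direction $c$. Thus,
in an $m$-split basis adapted to $y_{p,m}$ and $c$,
\begin{equation}\label{eq:ray}
 y_p(\nu)(e_i)=a_i+\nu c_i\quad(\nu\geq m),\qquad c_i=c(e_i).
\end{equation}
The $a_i$ are the norms of the images $\bar e_i$ in $\bar E$. For
$1\leq j\leq m$, let $W$ be the reduction of $y_{p,j}$. Let $v^+$ and $v^-$ be
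the velocities of $\varepsilon\mapsto y_p(j+\varepsilon)$ and
$\varepsilon\mapsto y_p(j-\varepsilon)$. The first is $j$-split and the second
is $(j-1)$-split.

\begin{defn}
An admissible pair is \emph{balanced} if the following conditions hold.
\begin{enumerate}
\item[(B1)] For all $p$ and $1\leq j\leq m$, every $j$-split subspace
$U\subset W$ satisfies $\deg_{v^+}U+\deg_{v^-}U\leq0$, with equality for $U=W$.
\item[(B2)] We have $\deg\bar E=0$, and every $\bar\theta$-invariant subbundle
of $\bar E$ which is graded by $\mu$ has degree at most zero.
\end{enumerate}
\end{defn}

By \eqref{eq:pairing}, condition (B1) is equivalent to
\begin{equation}\label{eq:B1}
 \langle v^+,w\rangle+\langle v^-,w\rangle\leq0
 \quad\text{for every $j$-split filtration $w$ of $W$.}
\end{equation}

\begin{prop}\label{prop:existence}
If $(E,\theta)$ is stable, then $\calJ$ attains its minimum. Every minimizer is
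balanced.
\end{prop}

\begin{proof}
\emph{Bounds.} Since $\deg E=0$, the functional is unchanged when a constant
$\kappa$ is added to $c$ and $j\kappa$ is added to $y_{p,j}$. We may thus assume
that the least weight of $c$ is zero. Let $\ell_p=\sum_jd(y_{p,j-1},y_{p,j})$.
The Cauchy--Schwarz inequality and \eqref{eq:busemann} give
$$
 \calJ\geq\frac1{2m}\sum_{p\in D}(\ell_p-m|c|)^2
 -\int_0^\infty\deg\{c\geq\mu\}\,d\mu,
$$
where the degrees are taken in $E$. For $\mu>0$ the subspace $\{c\geq\mu\}$ is
proper and $\theta$-invariant. Degrees of subspaces lie in finitely many cosets
of $\Z$. By stability, the degree of $\{c\geq\mu\}$ is therefore below a fixed
negative number, unless the subspace is zero. Hence $\calJ\geq0$, and $|c|$ and
the $\ell_p$ are bounded along a minimizing sequence.

\emph{Existence.} Represent each $y_{p,j}$ by a normalized $j$-split basis,
ordered so that its norms $\lambda_{p,j,i}$ lie in the simplex
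$0\leq\lambda_1\leq\dots\leq\lambda_r\leq1$. Represent $c$ by an $m$-split
complete flag $V_1\subset\dots\subset V_r$ and weights
$c_1\geq\dots\geq c_r=0$. Keep the bases and the flag fixed, and let the real
parameters vary in these closed sets. The Iwahori--Bruhat and Iwasawa
decompositions give
\begin{align*}
 d(y_{p,j-1},y_{p,j})^2
 &=\sum_i\bigl(\lambda_{p,j,i}-\lambda_{p,j-1,\varsigma(i)}-n_i\bigr)^2,\\
 \deg_y(c)
 &=\sum_{l<r}(c_l-c_{l+1})
 \Bigl(b_l+\sum_{p\in D}\sum_{i\in I_{p,l}}\lambda_{p,m,i}\Bigr).
\end{align*}
The permutations $\varsigma$, the subsets $I_{p,l}$ and the integers $n_i,b_l$
depend only on the bases and the flag. The condition on $\theta_n$ says that
$c_{l'}\geq c_l+1$ whenever $\theta_nV_l\ne0$, where $l'$ is least with
$\theta_nV_l\subset V_{l'}$.

Along the minimizing sequence the $n_i$ are bounded, and the $b_l$ are bounded
above. Pass to a subsequence on which the real parameters converge and the data
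$\varsigma,I_{p,l},n_i,l'$ are constant. Arrange also that each $b_l$ is
constant or tends to $-\infty$. In the second case $c_l-c_{l+1}\to0$, and the
term $-(c_l-c_{l+1})b_l$ is eventually nonnegative. Now combine the bases and
flag of one member of the subsequence with the limiting real parameters. This
gives an admissible pair whose value is at most the infimum.

\emph{First variation.} Move $y_{p,j}$ with a $j$-split velocity $w$. By
Lemma~\ref{lem:germs}, each of the two terms of $\calJ$ involving $y_{p,j}$ can
be computed in a single basis. The derivative is
$-\langle v^+,w\rangle-\langle v^-,w\rangle$, which proves \eqref{eq:B1}.

Next let $U=\bigoplus U_\mu$ be a graded invariant subbundle of $\bar E$. Refine
$c$ by giving $U_\mu\subset\gr^\mu_cV$ the weight $\mu+\varepsilon$. The pair
remains admissible for small $\varepsilon\geq0$. The derivative of $\calJ$ is
$$
 m|D|\sum_\mu\mu\operatorname{rank}U_\mu-\sum_\mu\deg_{\gr E^y}U_\mu
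 =-\deg_{\bar E}U.
$$
For $U=\bar E$ both signs of $\varepsilon$ are allowed. This proves (B2).
\end{proof}

\subsection{The Higgs field along a balanced path}

From now on $(c,y)$ is balanced. Stability of $(E,\theta)$ is no longer needed.
Fix $p\in D$, drop it from the notation, and write
$\phi_\alpha=\Theta_\alpha\,dz/z$. Choose an element $\alpha(S)$ in each cluster
$S$ of level $j$, and put
$$
 \xi_j=\Theta-\sum_S\Theta_{\alpha(S)}\pi_S.
$$
Thus $\xi_m$ is the nilpotent part of $\Theta$. Admissibility imposes no bound
on the $\xi_j$, but the balancing conditions do.

\begin{prop}\label{prop:higgs-bound}
We have $y(\nu)(\xi_j)\geq\nu$ for $j\leq\nu\leq j+1$ when $j<m$, and for
$\nu\geq m$ when $j=m$. For some $\kappa>0$,
$$
 y(\nu)(\xi_0)\geq\nu+\kappa(1-\nu),\qquad0\leq\nu\leq1.
$$
Moreover, $(\bar E,\bar\theta)$ is regular and semistable of degree zero.
\end{prop}

\begin{proof}
Let $\xi\ne0$ commute with all $\pi_\alpha$. We claim that $y(\nu)(\xi)$ is
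concave in $\nu$. On each geodesic piece this follows from \eqref{eq:opnorm}. At
$\nu=j$, the leading term of $\xi$ is a nonzero endomorphism $\bar\xi$ of $W$.
It shifts the grading modulo $\Z$ and preserves the clusters. The derivatives of
$y(j\pm\varepsilon)(\xi)$ at $\varepsilon=0$ are the largest numbers $\mu^\pm$
by which $\bar\xi$ raises the filtrations $v^\pm$. Write
$\deg=\deg_{v^+}+\deg_{v^-}$. The kernel and image of $\bar\xi$ are $j$-split,
so (B1) gives
$$
 0\geq\deg(\operatorname{im}\bar\xi)
 \geq\deg(W/\ker\bar\xi)+(\mu^++\mu^-)\operatorname{rank}\bar\xi
 \geq(\mu^++\mu^-)\operatorname{rank}\bar\xi.
$$
This proves the claim.

Put $g_j(\nu)=y(\nu)(\xi_j)-\nu$, and let $g=\min(0,g_j)$ on the $j$-th piece of
the path. Since $y(j)$ is $j$-split, we have $y(j)(\xi_{j-1}-\xi_j)\geq j$. So
if one of $g_{j-1}(j)$ and $g_j(j)$ is negative, the two functions agree near
$j$. It follows that $g$ is continuous, and locally concave where it is
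negative. We have $g_0(0)>0$ because $\theta$ is strongly parabolic. The
function $g_m$ is nondecreasing for $\nu\geq m$, by \eqref{eq:ray} and
admissibility. If $g$ were negative at some point, concavity would make it
strictly decreasing from that point on, which is impossible. Hence $g=0$. The
second inequality follows from concavity of $g_0$.

Apply the first inequality to the entries of $\xi_m$ with $c_i=c_l+1$. It gives
$\ord_p(\xi_m)_{il}+a_i-a_l\geq0$, so $\bar\theta$ is regular. Finally, a
subbundle is $\bar\theta$-invariant exactly when it is invariant under the
$\pi_\alpha$ and $\bar\theta_n$. The automorphisms acting by $e^{q\mu}$ on
$\gr_c^\mu$, with $q\in\R$, preserve the norms and rescale $\bar\theta_n$. They
therefore preserve the maximal destabilizing subbundle, which is thus graded.
Now (B2) gives semistability.
\end{proof}

The second property concerns Hermitian metrics on the reduction $W$ of $y(j)$.
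Call such a metric $H$ \emph{$j$-split} if the summands $\pi_SW_\lambda$ are
mutually orthogonal. Let $A^\pm$ be the $H$-self-adjoint operator whose
eigenspaces split $v^\pm$, with the weights as eigenvalues. Its norm is
independent of $H$.

\begin{lem}\label{lem:KN}
For every $\epsilon>0$ there is a $j$-split metric $H$ such that
$$
 \Bigl|\sum_S\pi_S(A^++A^-)\pi_S\Bigr|_H\leq\epsilon,
$$
where $S$ runs over the clusters of level $j$.
\end{lem}

\begin{proof}
The $j$-split metrics form a Hadamard manifold. For $\mu_0$ below all weights,
define
$$
 \mathcal K(H)=\sum_\pm\Bigl(\mu_0\log\det H
 +\int_{\mu_0}^\infty\log\det\bigl(H|_{\{v^\pm\geq\mu\}}\bigr)\,d\mu\Bigr),
$$
with determinants taken in fixed bases. Along a geodesic $He^{qB}$, the first
term is affine in $q$, and each integrand is the logarithm of a sum of
exponentials. Thus $\mathcal K$ is convex. Its derivative at $q=0$ is
$\tr((A^++A^-)B)$. Its slope at $q=+\infty$ is
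$-\langle v^+,w\rangle-\langle v^-,w\rangle$, where $w$ is the filtration whose
weights are the eigenvalues of $-B$. This slope is nonnegative by
\eqref{eq:B1}. Hence $\mathcal K+\epsilon\operatorname{dist}(H_0,\cdot)$ is
convex and has positive slope along every ray from $H_0$, so it attains a
minimum. At that point $|\tr((A^++A^-)B)|\leq\epsilon|B|$ for every $B$ which
preserves the summands and is self-adjoint.
\end{proof}

\section{Model metrics and comparison}\label{sec:comparison}

We continue to work at one point $p\in D$. Put
$$
 x=-\log|z|,\qquad\tau=\log t,\qquad\tau'=\tau+\log\tau,\qquad
 \nu=\tau'/x,\qquad x_j=\tau'/j.
$$
The coordinate $\zeta=\log z$ identifies a punctured disk with a cylinder
$x\geq x_0$, where $x_0\geq1$ is large and fixed. For a metric $k$ put
$$
 K(k)=-\partial_{\bar\zeta}(k^{-1}\partial_\zeta k)+t^2[\Theta,\Theta^{\dagger_k}].
$$
Thus $K(h_t)=0$. The construction depends on a number $\epsilon>0$. Constants
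$C$ are independent of $\epsilon$, constants $C_\epsilon$ may depend on it, and
$o(1)$ refers to $t\to\infty$ with $\epsilon$ fixed.

\subsection{The model metric}

Suppose that $y(\nu)$ is a geodesic on an interval $J$, and that a basis $e$ is
adapted to it there. On the annulus $\nu\in J$, let $k_e$ be the diagonal metric
with
$$
 |e_i|=\exp\bigl(-x\,y(\nu)(e_i)\bigr).
$$
The exponent is affine in $x$, so $k_e$ is flat. By \eqref{eq:opnorm}, every
fixed endomorphism $\xi$ satisfies
\begin{equation}\label{eq:size}
 |\xi|_{k_e}\leq C_{e,\xi}\exp\bigl(-x\,y(\nu)(\xi)\bigr).
\end{equation}

\begin{lem}\label{lem:interpolation}
Let $e,e'$ be two such bases, and let $J'$ be a compact interval in the interior
of $J$. On the annulus $\nu\in J'$, the metrics $k_e$ and $k_{e'}$ are mutually
bounded, uniformly for large $t$. For a fixed smooth function $\chi(\nu)$ with
values in $[0,1]$, the curvature of $(1-\chi)k_e+\chi k_{e'}$ is
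$O(\tau^{-2})$.
\end{lem}

\begin{proof}
Write $e'_l=\sum g_{il}e_i$. The affine function
$\ord_pg_{il}+y(\nu)(e_i)-y(\nu)(e'_l)$ is nonnegative on $J$. So it either
vanishes identically or has a positive lower bound on $J'$. Keep the leading
monomial of each entry of the first kind, and discard all other terms. In
unitary frames, the discarded terms are exponentially small in $\tau$, together
with their derivatives. The remaining matrix has entries of constant modulus and
is parallel for the two flat connections. Its determinant has constant nonzero
modulus, because both bases are adapted. Thus $k_e^{-1}k_{e'}$ is parallel and
bounded, with bounded inverse, up to exponentially small terms. The first two
$x$-derivatives of $\chi$ are $O(\tau^{-1})$ and $O(\tau^{-2})$, which gives the
curvature bound.
\end{proof}

For $0\leq j\leq m$, fix a $j$-split basis adapted to the $j$-th piece of the
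path, and call the resulting flat metric $k_j$. For $j=m$ we use the basis in
\eqref{eq:ray}.

For $1\leq j\leq m$, choose a normalized $j$-split basis for $y(j)$, and
identify its complex span with $W$. Let $\Lambda$ act by $\lambda$ on
$W_\lambda$, and choose $H$ as in Lemma~\ref{lem:KN}. Take homogeneous
$H$-orthonormal eigenbases of $A^+$ and $A^-$ which are $j$-split and
$(j-1)$-split, respectively. By Lemma~\ref{lem:germs}, they are adapted to
$y(\nu)$ for $0\leq\pm(\nu-j)\leq3\delta$, for some $0<\delta<1/10$ depending on
$\epsilon$. The corresponding flat metrics are
\begin{equation}\label{eq:corner}
 k_j^\pm=H\exp\bigl(-2x\Lambda-2j|x-x_j|A^\pm\bigr).
\end{equation}
They agree on the circle $x=x_j$.

\begin{defn}
The \emph{model metric} $k$ equals $k_j^\pm$ where
$0\leq\pm(\nu-j)\leq\delta$. It equals $k_j$ on the part of the $j$-th piece
which is at distance at least $2\delta$ from $\{1,\dots,m\}$. In between we
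interpolate by Lemma~\ref{lem:interpolation}. Finally, for
$x\leq x_*=\tau/(2m)$ we replace $k_m$ by the diagonal metric with
\begin{equation}\label{eq:outer}
 |e_i|=|z|^{a_i}\bigl(t\varrho(x)\bigr)^{-c_i},\qquad
 \varrho(x)=\tau\chi_0(x/\tau).
\end{equation}
Here $\chi_0$ is a fixed smooth positive function on $(0,\infty)$. It is the
identity on $(0,1/(4m)]$ and equals one near $1/(2m)$.
\end{defn}

The metric $k$ is continuous, and it is smooth away from the circles $x=x_j$. It
is adapted to $E$ at $p$. For $x\leq x_*$ it does not depend on $\epsilon$.

\begin{prop}\label{prop:residual}
Away from the circles $x=x_j$,
$$
 |K(k)|\leq Cx^{-2}\quad(x_0\leq x\leq x_*),\qquad
 \int_{x_*}^\infty\max_{|z|=e^{-x}}|K(k)|\,dx\leq\frac{C_\epsilon}\tau.
$$
\end{prop}

\begin{proof}
On the $j$-th piece the clusters of level $j$ are $k$-orthogonal, so
$[\Theta,\Theta^\dagger]=[\xi_j,\xi_j^\dagger]$. For $x\geq x_*$,
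Proposition~\ref{prop:higgs-bound} and \eqref{eq:size} give
$t|\xi_j|\leq C_\epsilon te^{-\tau'}=C_\epsilon/\tau$. For $x\geq x_1$ there is
an additional factor $e^{-\kappa(x-x_1)}$. The curvature is
$O(\tau^{-2})$ and is supported in a region of length $O(\tau)$. This proves the
second estimate.

For $x\leq x_*$ the curvature is bounded by $C|(\log\varrho)''|\leq Cx^{-2}$.
Apply \eqref{eq:size} with $\nu$ replaced by $\log(t\varrho)/x$, which is at
least $m$. It gives $t|\xi_m|\leq C/\varrho\leq C/x$.
\end{proof}

\subsection{The differential inequality}

Put $s=k^{-1}h_t$. For $1\leq l\leq r$ and $0<\beta\leq1$, define
$$
 u_\beta=\frac1\beta\log\tr\bigl({\textstyle\bigwedge^l}s\bigr)^\beta,\qquad
 Q_\beta=\frac{(\bigwedge^ls)^\beta}{\tr(\bigwedge^ls)^\beta}.
$$
Endomorphisms of $E$ act on $\bigwedge^lE$ as derivations. Both $u_\beta$ and
$u_1$ are within $C/\beta$ of the logarithm of the largest eigenvalue of
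$\bigwedge^ls$.

\begin{lem}\label{lem:inequality}
Wherever $k$ is smooth, we have
$\partial_\zeta\partial_{\bar\zeta}u_\beta\geq\tr(Q_\beta K(k))$.
\end{lem}

\begin{proof}
Exterior powers of harmonic bundles are harmonic, so we may take $l=1$.
Covariant derivatives and adjoints refer to $k$. Put $B=\nabla_\zeta s$ and
$Z=\tr s^\beta$. The equation $K(h_t)=0$ reads
$$
 \nabla_{\bar\zeta}(s^{-1}B)=K(k)+t^2[\Theta,s^{-1}\Theta^\dagger s-\Theta^\dagger].
$$
We have $\partial_\zeta Z=\beta\tr(s^{\beta-1}B)$. In an orthonormal eigenbasis
of $s$ at a point, it follows that
$$
 \frac1\beta\partial_{\bar\zeta}\partial_\zeta Z
 =\sum_{i,i'}\frac{s_i^\beta-s_{i'}^\beta}{s_i-s_{i'}}\,\frac{|B_{ii'}|^2}{s_i}
 +t^2\sum_{i,i'}(s_i^\beta-s_{i'}^\beta)\Bigl(\frac{s_i}{s_{i'}}-1\Bigr)|\Theta_{ii'}|^2
 +\tr(s^\beta K(k)),
$$
where the quotient means $\beta s_i^{\beta-1}$ if $s_i=s_{i'}$. All terms in the
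two sums are nonnegative. The diagonal terms of the first sum add up to
$\beta\sum s_i^{\beta-2}|B_{ii}|^2$. By the Cauchy--Schwarz inequality, this is
at least $|\partial_\zeta Z|^2/(\beta Z)$. Dividing by $Z$ proves the lemma.
\end{proof}

The corners are not small, but their effect on $u_\beta$ is small when $\beta$
is.

\begin{lem}\label{lem:jump}
The jump of $\partial_xu_\beta$ across the circle $x=x_j$ is at least
$-C(\epsilon+\beta\log\tau)$.
\end{lem}

\begin{proof}
By \eqref{eq:corner}, the jump of $k^{-1}\partial_xk$ is $-2j(A^++A^-)$. Hence
the jump of $\partial_xu_\beta$ is
\begin{equation}\label{eq:jump}
 2j\tr\bigl(Q_\beta(A^++A^-)\bigr).
\end{equation}

Let $S$ be a cluster of level $j$. On the annulus $|x-x_j|\leq1$, the
eigenvalues $\Theta_\alpha$ with $\alpha\in S$ are at distance at least
$\gamma=(Ct\tau)^{-1}$ from the others. Integrate the resolvent of $\Theta$ over
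the boundary of the union of the disks of radius $\gamma/2$ about them, and
expand in the strictly triangular part $\Theta_u$. This gives
$|\pi_S|_{h_t}\leq C(1+|\Theta_u|/\gamma)^r$, so
$$
 \log|\pi_S|_{h_t}\leq C\log\tau+r\log(1+t|\Theta_u|).
$$
The $L^2$ norm of a one-form is conformally invariant. Therefore
Proposition~\ref{prop:apriori}(a),(b) and the mean value inequality give
$|\pi_S|_{h_t}\leq\tau^C$ on the circle $x=x_j$.

On this circle put $h^0=\sum_Sh_t(\pi_S\,\cdot,\pi_S\,\cdot)$ and
$s^0=k^{-1}h^0$. Then $\tau^{-C}h^0\leq h_t\leq\tau^Ch^0$. The logarithm is
operator monotone, so $|\log s-\log s^0|_k\leq C\log\tau$. The map
$Y\mapsto e^Y/\tr e^Y$ is Lipschitz on Hermitian matrices. Hence $Q_\beta$
differs by at most $C\beta\log\tau$ from the operator $Q_\beta^0$ formed with
$s^0$.

The clusters are orthogonal for both $k$ and $h^0$. So $Q^0_\beta$ commutes with
the unitary transformations which are scalar on each cluster. Averaging over
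them replaces $A^++A^-$ by its block diagonal part in
$\tr(Q^0_\beta(A^++A^-))$. By Lemma~\ref{lem:KN}, this trace is at most
$C\epsilon$ in absolute value. Since $|A^\pm|\leq C$, the lemma follows from
\eqref{eq:jump}.
\end{proof}

\subsection{The growth estimate}

Let $M(x)$ be the maximum of $u_1=\log\tr\bigwedge^ls$ on the circle
$|z|=e^{-x}$.

\begin{prop}\label{prop:growth}
As $t\to\infty$, locally uniformly in $x\geq x_0$,
$$
 M(x)\leq M(x_0)+C\log x+o(1).
$$
\end{prop}

\begin{proof}
Take $\beta=\tau^{-1/2}$. By Proposition~\ref{prop:residual} and
Lemmas~\ref{lem:inequality} and~\ref{lem:jump}, we have
$\Delta u_\beta\geq-\omega$ as distributions, for a positive measure $\omega$ in
the variable $x$. It has density $Cx^{-2}$ on $[x_0,x_*)$, and mass at most
$C\epsilon+o(1)$ on $[x_*,\infty)$. Put
$$
 G(x)=\int_{x_0}^x\omega([x',\infty))\,dx'.
$$
Then $G\geq0$ and $u_\beta-G$ is subharmonic. For fixed $t$ we have
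$u_\beta=O(\log x)$ as $x\to\infty$, because $h_t$ and $k$ are both adapted to
$E$. The Phragm\'en--Lindel\"of principle bounds $u_\beta-G$ by its maximum on
$x=x_0$. We evaluate at $x_*=\tau/(2m)$ and use
$|u_\beta-u_1|\leq C\tau^{1/2}$. This gives
\begin{equation}\label{eq:far}
 M(x_*)-M(x_0)\leq G(x_*)+C\tau^{1/2}\leq(C\epsilon+o(1))\,x_*.
\end{equation}

There is no corner in $[x_0,x_*]$, so Lemma~\ref{lem:inequality} applies there
with $\beta=1$. It shows that $u_1-C\log x$ is subharmonic. By the three circles
theorem, $M(x)-C\log x$ is convex on this interval. With \eqref{eq:far} we
obtain
$$
 M(x)\leq M(x_0)+C\log x+(C\epsilon+o(1))(x-x_0).
$$
The function $M$ on $[x_0,x_*]$ does not depend on $\epsilon$, so we may let
$\epsilon\to0$.
\end{proof}

\section{Convergence of the harmonic metrics}\label{sec:convergence}

We first identify all subsequential limits under the assumption
\eqref{eq:split}, and then descend from the splitting cover.

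\subsection{Identification of the limit}

\begin{lem}\label{lem:collineation}
Let a group act linearly on two Hermitian spaces $\bar U$ and $U$ of dimension
$r$. Let $f_n:\bar U\to U$ be linear isomorphisms. Suppose that, for each $l$,
scalar multiples of $\bigwedge^lf_n$ converge to a nonzero equivariant map
$f^{(l)}$. Then $\bar U$ and $U$ have the same Jordan--H\"older factors.
\end{lem}

\begin{proof}
Take singular value decompositions, with
$\sigma_{n,1}\geq\dots\geq\sigma_{n,r}$. After passing to a subsequence, the
orthonormal bases converge to $(\bar e_i)$ and $(e_i)$, and the ratios
$\sigma_{n,i+1}/\sigma_{n,i}$ converge. Each $f^{(l)}$ is diagonal in the limit
bases. Let $l_1<\dots<l_{q-1}$ be the indices at which the ratio tends to zero,
and put $l_0=0$, $l_q=r$. Define
$$
 I_a=\langle e_1,\dots,e_{l_a}\rangle,\qquad
 K_a=\langle\bar e_{l_a+1},\dots,\bar e_r\rangle.
$$
For $a\geq1$ the map $f^{(l_a)}$ has rank one, with image $\det I_a$ and coimage
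$\det(\bar U/K_a)$. So $I_a$ and $K_a$ are invariant, and these two characters
agree. The map $f^{(l_a+1)}$ has image $\det I_a\otimes I_{a+1}/I_a$ and coimage
$\det(\bar U/K_a)\otimes K_a/K_{a+1}$. Hence $K_a/K_{a+1}\simeq I_{a+1}/I_a$ for
$0\leq a<q$.
\end{proof}

\begin{thm}\label{thm:balanced}
Let $(E,\theta)$ be polystable and satisfy \eqref{eq:split}, and let $(c,y)$ be
a balanced pair. Then $(E,\theta_s+t\theta_n,h_t)$ converges, modulo unitary
gauge, to the harmonic bundle attached to the sum of the Jordan--H\"older
factors of $(\bar E,\bar\theta)$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:apriori}(c), it suffices to identify the limit
$(E_\infty,\theta_\infty,h_\infty)$ of an arbitrary convergent sequence.

The curve $X^\circ$ is affine. So the filtration $c$ has a holomorphic splitting
$\iota:\bar E\to E$ over $X^\circ$ which commutes with the $\pi_\alpha$. Let
$f_t$ be $t^\mu\iota$ on $\gr_c^\mu$. Since $\theta_n$ raises $c$ by at least
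one,
\begin{equation}\label{eq:intertwine}
 f_t^{-1}(\theta_s+t\theta_n)f_t\longrightarrow\bar\theta
\end{equation}
locally uniformly on $X^\circ$. Near $p\in D$, the basis in \eqref{eq:ray}
satisfies $f_t^{-1}(t^{c_i}e_i)\to\bar e_i$. By \eqref{eq:outer}, the metric
$f_t^*k$ therefore converges locally uniformly on $x\geq x_0$ to the diagonal
metric $\bar k$ with
$$
 |\bar e_i|=|z|^{a_i}x^{-c_i}.
$$
Extend $\bar k$ to a smooth metric on $\bar E|_{X^\circ}$. It is adapted to
$\bar E$.

Let $X_0$ be the complement of the disks $x>x_0$. Divide $\bigwedge^lf_t$ by the
maximum on $X_0$ of its norm with respect to $\bar k$ and $h_t$. On compact
subsets of the punctured disks, the squared Hilbert--Schmidt norm of
$\bigwedge^lf_t$ is $(1+o(1))\tr\bigwedge^ls$. By
Proposition~\ref{prop:growth}, the normalized maps are locally bounded on
$X^\circ$. They are holomorphic, and the holomorphic structures on the target
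converge after the gauge transformations. A subsequence thus converges to a
holomorphic map
$$
 f^{(l)}:{\textstyle\bigwedge^l}\bar E\longrightarrow{\textstyle\bigwedge^l}E_\infty.
$$
Its maximum on $X_0$ is one, and $|f^{(l)}|\leq Cx^C$ near $D$. By
\eqref{eq:intertwine} it commutes with the Higgs fields. The growth bound and
(S1) show that it is a morphism of filtered Higgs bundles.

The bundle $\bar E$ is semistable of degree zero by
Proposition~\ref{prop:higgs-bound}, and $E_\infty$ is polystable of degree zero
by (S1). By Lemma~\ref{lem:tannaka}, their fibers at $o\in X^\circ$ are
representations of the Tannakian group. The maps $f^{(l)}_o$ are equivariant,
and they are nonzero because the fiber functor is faithful.
Lemma~\ref{lem:collineation} shows that $\bar E$ and $E_\infty$ have the same
Jordan--H\"older factors. We conclude by (S1).
\end{proof}

Together with Proposition~\ref{prop:existence}, this proves
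Theorem~\ref{thm:identify}.

\subsection{Descent from the splitting cover}\label{subsec:descent}

We now drop the assumption \eqref{eq:split}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The pullback of $(E,t\theta,h_t)$ to $\widetilde X$ is isomorphic to the
orthogonal sum of the harmonic bundles of its stable summands. By
Theorem~\ref{thm:identify}, the pulled-back family has a limit $\widetilde E$.
The cover is unramified over $X^\circ$, so the local estimates of
Proposition~\ref{prop:apriori} descend. Every sequence thus has a subsequential
limit on $X^\circ$. Such a limit is a direct summand of
$\varpi_*\widetilde E$. Hence there are only finitely many of them up to
isomorphism.

The gauge class of $(E,t\theta,h_t)$ depends continuously on $t\in[1,\infty)$.
This is well known, and it also follows from the argument above. Indeed, let
$t\to t_0$ and take $k=h_{t_0}$. Then
$K(k)=(t^2-t_0^2)[\Theta,\Theta^\dagger]$ decays exponentially in $x$, because
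$\theta$ is strongly parabolic. Lemma~\ref{lem:inequality} and the maximum
principle give $M(x)\leq M(x_0)+o(1)$. The proof of Theorem~\ref{thm:balanced},
with $\bar E=E$ and $f_t$ the identity, then identifies every subsequential
limit with $(E,t_0\theta,h_{t_0})$.

Put $\theta_t=\theta_s+t\theta_n$ and fix a loop in $X^\circ$. The trace of the
holonomy of $\nabla_{h_t}+\theta_t+\theta_t^\dagger$ along this loop is
continuous in $t$. It is bounded and has finitely many limit values as
$t\to\infty$, so it converges. All subsequential limits therefore have the same
monodromy character. The eigenvalues of their Higgs fields have zero residues,
so they are isomorphic by (S3). This proves convergence.

The generalized eigenspaces of $\theta_\infty$ are orthogonal and parallel. They
form a tame harmonic bundle $(\mathcal V,N)$ on $\Sigma^\circ$, where $N$ is the
nilpotent part. On the splitting cover, multiplication by $e^{\ii\phi\mu}$ on
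$\gr^\mu_c$ fixes $\theta_s$ and multiplies $\bar\theta_n$ by $e^{\ii\phi}$. So
all rotations of $(\mathcal V,N)$ have isomorphic pullbacks. As above, they fall
into finitely many isomorphism classes. The circle has no proper subgroup of
finite index, so there is only one class. Now (S4) applies.
\end{proof}

\section{Reduced spectral curves}\label{sec:reduced}

Suppose that all $r_\alpha$ equal one. On the splitting cover, a filtration $c$
and an $m$-split norm are each given by one real number for each eigenline. The
bundle $\bar E$ is a sum of filtered line bundles of degree zero.

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
It suffices to work on the splitting cover.

(a) The stable summands have disjoint eigenvalues and are orthogonal, so we may
treat them separately. Give $\bar E$ its flat adapted metric. In the proof of
Theorem~\ref{thm:balanced}, the maps $f_t$ and $f^{(l)}$ are diagonal. Each
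entry of $f^{(l)}$ is a morphism of filtered line bundles of degree zero, so its
norm is constant. Hence the logarithm of each ordered singular value of $f_t$
has oscillation $o(1)$ on compact sets. The eigenlines are asymptotically
orthogonal, so these singular values are asymptotic to the norms of $f_t$ on the
eigenlines. The norms are continuous, so on a connected compact set the
logarithm of each has oscillation $o(1)$. This gives locally uniform convergence
after rescaling. The curvature of $h_t|_L$ tends to zero with all derivatives,
so the convergence is smooth. The weights are those of $\bar E$.

(b) For each $p$, consider $\sum_jd(y_{p,j-1},y_{p,j})^2$ on chains of $j$-split
norms starting at $y_{p,0}$. It attains its minimum, as in
Proposition~\ref{prop:existence}. Along a geodesic between two distinct chains
every term is convex, and the term of the first index at which they differ is
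strictly convex. So the minimizer is unique, and it is characterized by (B1)
with $c=0$.

The equality case of (B1) says that the norm induced by $y_p(\nu)$ on $\det V$
is affine in $\nu$. It is constant for $\nu\geq m$, hence for all $\nu$. Thus
$\deg\bar E=0$. By uniqueness, the Galois group preserves the collection of
chains. It permutes the eigenlines transitively, so they all have the same
degree in $\bar E$, which must be zero. Hence $(0,y)$ is balanced, and
Theorem~\ref{thm:balanced} applies.

(c) Let $\lambda_\alpha$ be the roots of $P$, and put
$\sigma_\alpha=\pi_\alpha\sigma$. Define a symmetric pairing for which the
$\sigma_\alpha$ are orthogonal and
$$
 (\sigma_\alpha,\sigma_\alpha)=\partial_\lambda P(\lambda_\alpha)^{-1}.
$$
Near $p$ the bundle is $\mathcal O[\lambda]/(P)$, and this is its residue
pairing, which is perfect. Passing to the dual norm is therefore an isometry of
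the building which fixes $y_{p,0}$ and preserves the $j$-split norms. By
uniqueness it fixes $y_{p,m}$. Hence
$2y_{p,m}(\sigma_\alpha)=-\ord_p\partial_\lambda P(\lambda_\alpha)$.
\end{proof}

Suppose that the spectral curve is smooth and totally ramified over $p$. Then
the stabilizer of $p$ permutes the eigenlines transitively, so the weight is
determined by $\det E$ alone. For the family of \cite{Cao26}, the limit is thus
the decoupled metric used there, independently of the parabolic parameter.

\begin{ex}\label{ex:two}
Let $E$ be an ordinary stable Higgs bundle of rank two with saturated eigenlines
$L_1,L_2$. Put $n_p=1+\ord_p(\phi_1-\phi_2)$, and let $\ell_p$ be the length of
$E/(L_1\oplus L_2)$ at $p$. We record weights on local generators of the $L_i$,
and take $c=(\gamma,-\gamma)$.

If $2n_p|\gamma|\leq\ell_p$, the balanced path runs straight to the point
$(\ell_p/2,\ell_p/2)$, which it reaches at time $n_p$. Otherwise it is the ray
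from $y_{p,0}$ in the direction $c$. So the weight $a_{p,1}$ is the point of
$[0,\ell_p]$ nearest to $\ell_p/2-n_p\gamma$, and $a_{p,2}=\ell_p-a_{p,1}$.
Condition (B2) becomes
$$
 \deg L_1+\sum_{p\in D}a_{p,1}=0.
$$
These are the weights found in \cite{Moc16}.
\end{ex}

\begin{ex}\label{ex:three}
Let the spectral curve be irreducible of degree three. Suppose that it has three
unramified branches at a non-parabolic point $p$, with
$$
 \ord_p(\phi_3-\phi_1)=\ord_p(\phi_3-\phi_2)=n_1-1,\qquad
 \ord_p(\phi_1-\phi_2)=n_2-1,
$$
where $2\leq n_1<n_2$. Suppose that $E$ is generated near $p$ by eigenvectors
$e_1,e_2,e_3$ together with $z^{-1}(e_1+e_2+e_3)$. Put
$$
 q=\frac1{4n_2-n_1},\qquad a=n_2q,\qquad b=(2n_2-n_1)q.
$$
Let $y(n_1)$ take the values $(b,b,1-2b)$ on the adapted basis
$(e_1+e_2,e_3,e_1)$. Let $y(n_2)$ take the values $(a,a,b)$ on the adapted basis
$(e_1,e_2,e_3)$. Join $y(0)$, $y(n_1)$ and $y(n_2)$ by geodesics.

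At $n_1$, the weights of $(v^-,v^+)$ on $W_{1-2b}$ are $(-q,q)$. Their totals on
$W_b$ are $(q,-q)$. The two split lines in $W_b$ have weights $(-b/n_1,-q)$ and
$(-b/n_1,0)$. At $n_2$ we have $v^+=0$. There $v^-$ has weight $q$ on $e_1+e_2$,
weight $-q$ on $e_1$ and on $e_2$, and weight $0$ on $e_3$. At the other
integers the path is straight. So (B1) holds, and the limiting weights are
$$
 \Bigl(\frac{n_2}{4n_2-n_1},\ \frac{n_2}{4n_2-n_1},\ \frac{2n_2-n_1}{4n_2-n_1}\Bigr).
$$
The position of $E$ relative to its eigenlines is symmetric and independent of
$n_1,n_2$, whereas the weights are not. For $(n_1,n_2)=(2,3)$ they equal
$(3/10,3/10,2/5)$.
\end{ex}

\end{document}
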